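\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The abelian Higgs model without self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study critical points with bounded energy, as $\eps\to0$, of the functionals
$$E_{\eps,\lambda}(u,\nabla)=\int_M\Big(|\nabla u|^2+\eps^2|F_\nabla|^2+\frac{\lambda}{4\eps^2}(1-|u|^2)^2\Big)$$
on a Hermitian line bundle over a closed, oriented $n$-manifold. In the self-dual case $\lambda=1$, Pigati and Stern proved that the energy concentrates on a stationary integral $(n-2)$-varifold.

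We treat every coupling $\frac13<\lambda<3$, in every dimension $n\ge3$. The energy concentrates on a closed $(n-2)$-rectifiable set carrying a divergence-free, uniformly elliptic tangential stress, and the curvatures converge to an integral cycle. The set is a stationary geodesic network if $n=3$. If $\lambda\to1$, at any rate, the limit is a stationary integral varifold in all dimensions.

The stress cannot be removed from the statement: for each $1<\lambda<3$ we construct critical points on $S^2\times S^2$ whose limiting energy is not the weight of any stationary varifold.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Hutchinson and Tonegawa \cite{HT}, solutions of the Allen--Cahn equation with bounded energy concentrate along stationary integral varifolds of codimension one. The proof rests on a pointwise comparison between the two terms of the energy, which yields a monotonicity formula. No such comparison is available for Allen--Cahn systems, and Bethuel's theory for systems \cite{Bet} is confined to planar domains. This paper addresses the same difficulty in codimension two.

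Let $L\to M$ be a Hermitian line bundle over a Riemannian manifold $(M^n,g)$. For a section $u$ and a metric connection $\nabla$ with curvature $F_\nabla=-i\omega$, the abelian Higgs energy is
\begin{equation}\label{energy}
E_{\eps,\lambda}(u,\nabla):=\int_M e,\qquad e:=|\nabla u|^2+\eps^2|\omega|^2+\frac{\lambda}{4\eps^2}(1-|u|^2)^2 .
\end{equation}
The coupling $\lambda>0$ cannot be scaled away. The ranges $\lambda<1$ and $\lambda>1$ describe superconductors of type I and type II. At the self-dual value $\lambda=1$, all planar solutions of finite energy solve a first-order system and have energy in $2\pi\mathbb N$ \cite{Tau,JT}.

For $\lambda=1$, Pigati and Stern \cite{PS} proved the analogue of the Hutchinson--Tonegawa theorem: the energy of critical points concentrates on a stationary integral $(n-2)$-varifold. The theory has since been extended to $\Gamma$-convergence \cite{PPS}, the gradient flow \cite{PPS2}, the realization of nondegenerate minimal submanifolds \cite{DP}, Allard-type regularity \cite{DHP,NW}, and stable solutions \cite{BGH}. These works all concern the self-dual energy.

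Self-duality enters \cite{PS} through the bound $\eps|\omega|\le\frac1{2\eps}(1-|u|^2)+C$. It says that the second term in \eqref{energy} is essentially dominated by the third, and it gives the $(n-2)$-monotonicity formula. The argument breaks down for $\lambda\ne1$, and the strong dependence on the coupling is pointed out in the introductions of \cite{PS} and \cite{PPS}. We know of no earlier result on the concentration set of general critical points with fixed $\lambda\neq1$ in dimension $n\ge3$.

To state ours, recall the stress-energy tensor
\begin{equation}\label{stress}
T(X,Y):=e\,g(X,Y)-2\langle\nabla_Xu,\nabla_Yu\rangle-2\eps^2\langle\iota_X\omega,\iota_Y\omega\rangle ,
\end{equation}
and set
$$\delta(\lambda):=2\,\frac{|\lambda-1|}{\lambda+1}.$$
Note that $\delta(1)=0$, and that $\delta(\lambda)<1$ exactly when $\frac13<\lambda<3$.

\begin{thm}\label{main}
Let $L\to M$ be a Hermitian line bundle over a closed, oriented Riemannian manifold of dimension $n\ge3$. Let $\lambda_\eps\to\lambda\in(\frac13,3)$ as $\eps\to0$, and let $(u_\eps,\nabla_\eps)$ be smooth critical points of $E_{\eps,\lambda_\eps}$ with energy at most $\Lambda<\infty$. Then the following hold along a subsequence.
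\begin{enumerate}
\item[(i)] The measures $\mu_\eps:=\frac1{2\pi}e_\eps\vol_g$ converge weakly to $\mu=\theta\,\cH^{n-2}\res\Sigma$, where $\Sigma=\spt\mu$ is $(n-2)$-rectifiable and
$$\mu(B_r(x))\ge c(M,\Lambda,\lambda)\,r^{n-2}\qquad\text{for }x\in\Sigma,\ 0<r<\operatorname{inj}(M).$$
For each $0<\rho<1$, the sets $\{|u_\eps|\le\rho\}$ converge to $\Sigma$ in the Hausdorff topology.
\item[(ii)] The measures $\frac1{2\pi}T_\eps\vol_g$ converge weakly to $S\mu$, where
$$\int_M\langle S,DX\rangle\,d\mu=0\qquad\text{for all $C^1$ vector fields }X.$$
If $\Pi$ denotes the orthogonal projection onto $T_x\Sigma$, then $\mu$-a.e.
$$(1-\delta(\lambda))\,\Pi\le S\le\Pi,\qquad\tr(\Pi-S)\le\delta(\lambda).$$
\item[(iii)] The currents dual to $\frac1{2\pi}\omega_\eps$ converge to an integral $(n-2)$-cycle $\Gamma$, Poincar\'e dual to $c_1(L)$, with $\min\{1,\sqrt\lambda\}\,|\Gamma|\le\mu$.
\item[(iv)] If $n=3$, then $(\tr S)\mu$ is the weight of a stationary rectifiable $1$-varifold with support $\Sigma$ and density bounded away from zero.
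\item[(v)] If $\lambda=1$, then $\mu$ is the weight of a stationary integral $(n-2)$-varifold, and the zero sets $u_\eps^{-1}(0)$ also converge to $\Sigma$.
\end{enumerate}
\end{thm}

The case $\lambda_\eps\equiv1$ is the main theorem of \cite{PS} (for $n=2$, pull back to $M\times S^1$). Part (v) needs no rate for the convergence $\lambda_\eps\to1$. In (iv), the structure theorem of Allard and Almgren \cite{AA} shows that $\Sigma$ is a geodesic network: outside a closed $\cH^1$-null set it consists of geodesic arcs, each with constant tension $\theta\tr S$. The proof of (i)--(iv) also applies to an open set of non-quartic potentials; see Remark \ref{general}.

Part (ii) is a stationarity condition in which the tension of $\Sigma$ is allowed to depend on the direction. One might hope to improve it to $S=\Pi$, which would make $\mu$ the weight of a stationary varifold. This fails for every type II coupling in our range.

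\begin{thm}\label{example}
Let $1<\lambda<3$. On a line bundle over the standard $S^2\times S^2$ there are critical points of $E_{\eps,\lambda}$, with bounded energy as $\eps\to0$, such that no subsequential limit of $\mu_\eps$ is the weight of a stationary $2$-varifold.
\end{thm}

These solutions have a screw symmetry with pitch of order $\eps$. They are motivated by the helical filaments of \cite{DDMR} and by the periodic pseudo-profiles discussed in \cite{Bet}.

\begin{remark}
Several questions remain open. We do not know whether the range $(\frac13,3)$ is optimal, whether $S=\Pi$ when $\lambda<1$, or whether the zero sets fill out all of $\Sigma$ when $\lambda\ne1$. For $n\ge4$ and $\lambda\neq1$ we do not decide whether the set $\Sigma$ always supports some stationary varifold; Theorem \ref{example} concerns the measure $\mu$.
\end{remark}

The proof of Theorem \ref{main} uses no monotonicity formula, and has two main steps. First, we show that $\tr T\ge(n-2-\delta(\lambda)-o(1))\,e$, up to a Laplacian and a small error. For $\lambda>1$ the Laplacian is that of a truncated logarithm of the discrepancy. Second, we show that a set of small $(n-2)$-dimensional Hausdorff content admits a $1$-Lipschitz map $F$, close to the identity, whose differential has rank almost at most $n-3$ on the set. Since $n-2-\delta(\lambda)>n-3$, testing $\operatorname{div}T=0$ against $x-F(x)$ forces small energy to decay. This gives a clearing-out theorem, from which the rest follows.

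The second step has close relatives. Lipschitz perturbations that collapse sets are studied by Bate \cite{Bate} and Tak\'a\v c \cite{Tak}. The use of the Monge--Amp\`ere equation for divergence-free tensors is due to Serre \cite{Serre}. Projections onto planes replace monotonicity in the work on anisotropic Michael--Simon inequalities by De Philippis--Pigati \cite{DP2}, following Almgren, and by Firester--Tsiamis \cite{FT}. Bounds on thin sets for measures satisfying a first-order PDE are proved by De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR}. We claim no priority for this general principle, and give a direct proof of the form we need. The Bochner identities, and the slicing scheme used for (v), are taken from \cite{PS}.

\subsection{Organization of the paper}
Section \ref{s.eq} fixes notation, and Section \ref{s.boch} contains the pointwise estimates. The trace inequality is proved in Section \ref{s.inner} and the clearing-out theorem in Section \ref{s.clear}. Theorems \ref{main} and \ref{example} are proved in Sections \ref{s.limit} and \ref{s.ex}. The collapsing maps are constructed in the Appendix.

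\section{The equations with general coupling}\label{s.eq}

We write $m:=n-2$ and $\Delta=\operatorname{div}\operatorname{grad}$, and use the norm $|\omega|^2=\sum_{j<k}\omega(e_j,e_k)^2$. Locally $\nabla=d-iA$ and $\omega=dA$. Critical points of $E_{\eps,\lambda}$ solve
\begin{equation}\label{EL}
\nabla^*\nabla u=\frac{\lambda}{2\eps^2}(1-|u|^2)u,\qquad \eps^2d^*\omega=\langle\nabla u,iu\rangle .
\end{equation}
The two-form $\psi(X,Y):=2\langle i\nabla_Xu,\nabla_Yu\rangle$ satisfies $|\psi|\le|\nabla u|^2$, and
\begin{equation}\label{london}
\eps^2\Delta_H\omega=d\langle\nabla u,iu\rangle=\psi-|u|^2\omega ;
\end{equation}
see \cite[Section 2]{PS}. It is convenient to use the scale-invariant quantities
$$s:=|u|^2,\qquad q:=\eps|\nabla u|,\qquad b:=\eps^2|\omega|,\qquad W:=\frac\lambda4(1-s)^2,$$
so that $\eps^2e=q^2+b^2+W$.

In Sections \ref{s.boch}--\ref{s.clear}, $(u,\nabla)$ is a smooth solution of \eqref{EL} on the closed manifold $M$, with $\frac13\le\lambda\le3$ and energy at most $\Lambda$. Unless indicated otherwise, constants depend only on $M$ and $\Lambda$, and $\eps$ is small in terms of these. Differential inequalities for Lipschitz functions are meant distributionally.

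\section{Bochner inequalities and pointwise bounds}\label{s.boch}

The first equation in \eqref{EL} gives
\begin{equation}\label{Ds}
\eps^2\Delta s=2q^2-\lambda s(1-s),
\end{equation}
so $s\le1$ by the maximum principle. From \eqref{london}, the Weitzenb\"ock formula and Kato's inequality,
\begin{equation}\label{Db}
\eps^2\Delta b\ge sb-q^2-C\eps^2b .
\end{equation}
With $\lambda$ retained, the Bochner formula of \cite[Section 3]{PS} for $\nabla u$ reads
\begin{align*}
\tfrac12\Delta|\nabla u|^2&=|\nabla^2u|^2+\eps^{-2}\Big(|\langle iu,\nabla u\rangle|^2+\lambda|\langle u,\nabla u\rangle|^2-\frac\lambda2(1-s)|\nabla u|^2\Big)\\
&\quad-2\langle\omega,\psi\rangle+\operatorname{Ric}(\nabla u,\nabla u).
\end{align*}
Since $|\langle iu,\nabla u\rangle|^2+|\langle u,\nabla u\rangle|^2=s|\nabla u|^2$, Kato's inequality yields
\begin{equation}\label{Dq}
\eps^2\Delta q\ge\big(\tfrac13s-\tfrac32(1-s)-2b-C\eps^2\big)q .
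\end{equation}
We now introduce
$$w:=q+b+(1-s),\qquad \xi:=b+\frac s2 .$$
Then $C^{-1}w^2\le\eps^2e\le w^2$, and combining \eqref{Ds}--\eqref{Dq} gives
\begin{align}
\eps^2\Delta w&\ge\tfrac14w-Cw^2,\label{Dw}\\
\eps^2\Delta\xi&\ge s\Big(b-\frac\lambda2(1-s)\Big)-C\eps^2b.\label{Dxi}
\end{align}
The function $(\xi-\frac12)/\eps$ is the discrepancy of \cite{PS}, which goes back to \cite{JT}. On $\{\xi>\frac12\}$ we have $b>0$, so $\xi$ is smooth there.

We will use the local maximum principle in the following form. If $f\ge0$ is Lipschitz and $\Delta f\ge-K_1r^{-2}f-K_2$ on a small ball $B_r(x)$, then
\begin{equation}\label{mvi}
f(x)\le C(M,K_1)\Big(r^{-n}\int_{B_r(x)}f+K_2r^2\Big).
\end{equation}

\begin{lem}\label{l.sup}
We have $\xi\le\frac12\max\{1,\lambda\}+C\eps^{2/(n+2)}$ and $w\le C$.
\end{lem}

\begin{proof}
Let $a_0:=\max\{1,\lambda\}$ and $f:=(\xi-a_0/2)^+\le b$. Where $f>0$ we have $b>\frac12(a_0-s)\ge\frac\lambda2(1-s)$ and $b\le f+\frac32$. Hence \eqref{Dxi} gives $\Delta f\ge-Cf-C$ on $M$. Also $\int_Mf\le C\|b\|_{L^2}\le C\eps$. The first bound follows from \eqref{mvi} with $r=\eps^{1/(n+2)}$.

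In particular $b\le C$. By \eqref{Ds} and \eqref{Dq}, $\eps^2\Delta(q+s)\ge2q^2-Cq-C$ on $\{q>0\}$. Evaluating at a maximum point of $q+s$ gives $q\le C$.
\end{proof}

Our estimates are best expressed in terms of the measure
$$\nu_\eps:=\eps^{-2}w\vol_g ,$$
which is linear in $w$ but still comparable to the energy.

\begin{lem}\label{l.nu}
For all $x\in M$ and $0\le\chi\in C^2(M)$,
\begin{gather}
e\vol_g\le w\,\nu_\eps\le C\nu_\eps,\label{nu1}\\
\int\chi\,d\nu_\eps\le C\int\chi e+C\eps^2\int|\Delta\chi|\,d\nu_\eps,\label{nu2}\\
w(x)\le C\eps^{-m}\nu_\eps(B_\eps(x)).\label{nu3}
\end{gather}
In particular, $\nu_\eps(M)\le C$.
\end{lem}

\begin{proof}
The first line follows from $\eps^2e\le w^2$ and $w\le C$. For the second, integrate \eqref{Dw} against $\eps^{-2}\chi$. For the third, apply \eqref{mvi} to $\Delta w\ge-C\eps^{-2}w$.
\end{proof}

\begin{lem}\label{l.cpt}
For each $k\geq0$ we have $\eps^k|\nabla^ku|+\eps^{k+2}|D^k\omega|\le C_k$. In particular $|dw|\le C/\eps$.
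\end{lem}

\begin{proof}
Dilate the metric so that $\eps=1$. By \eqref{london} and Lemma \ref{l.sup}, $\omega$ and $\Delta_H\omega$ are bounded, so $\omega$ is locally bounded in $C^{1,1/2}$. So is the connection form in the radial gauge, $A(x)=\int_0^1t\,\iota_x\omega(tx)\,dt$. Schauder estimates for the first equation in \eqref{EL} then bound $u$ in $C^{2,1/2}$. Now return to \eqref{london} and iterate.
\end{proof}

Consequently, if $\eps_j\to0$ and we dilate a sequence of solutions by $1/\eps_j$ around arbitrary points, a subsequence converges in $C^\infty_{\rm loc}(\R^n)$, in the radial gauge, to an entire solution with $\eps=1$. We call such a limit a \emph{bubble}.

\section{Inner variations and the trace inequality}\label{s.inner}

The tensor \eqref{stress} is divergence-free for solutions of \eqref{EL}; the computation in \cite[Section 4]{PS} does not depend on the potential. Thus
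\begin{equation}\label{divT}
\int_M\langle T,DX\rangle=0\qquad\text{for all $C^1$ vector fields }X.
\end{equation}
Directly from the definition,
\begin{equation}\label{Talg}
-e\,g\le T\le e\,g,\qquad\tr T=m\,e-2\eps^{-2}(b^2-W).
\end{equation}
The next estimate takes the place of the pointwise comparison between $b^2$ and $W$.

\begin{prop}\label{p.trace}
For every $\sigma>0$ there are $\eps_\sigma,C_\sigma>0$ such that, for $\eps\le\eps_\sigma$ and $0\le\chi\in C^2(M)$,
$$\int\chi\tr T\ge(m-\delta(\lambda)-\sigma)\int\chi e-C_\sigma\eps^2\int(\chi+|\Delta\chi|)\,d\nu_\eps .$$
\end{prop}

\begin{proof}
Let $a:=\max\{1,\lambda\}+\tau$, with $\tau\in(0,1)$ to be chosen, and set
$$p:=\frac a2(1-s),\qquad h:=\frac12(a-s),\qquad\zeta:=h-b=\frac a2-\xi .$$
By Lemma \ref{l.sup}, $\zeta\ge\tau/4$ for small $\eps$. We claim that
\begin{equation}\label{alg}
b^2-ph\le\frac{a(a-1)}4\,\mathbf 1_{\{\xi>1/2\}}\,\frac{s(b-p)}\zeta .
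\end{equation}
If $\xi\le\frac12$, then $b\le\frac12(1-s)\le p\le h$, and \eqref{alg} holds. Suppose $\xi>\frac12$. Since $\frac{a-1}2s=h-p=\zeta+(b-p)$, the right-hand side equals
$$\frac a2(b-p)+\frac a2\,\frac{(b-p)^2}\zeta\ge\frac a2(b-p).$$
The left-hand side equals $h(b-p)-\zeta b$, and $h=\frac a2-\frac s2$. It therefore suffices to show that
$$\frac s2(p-b)\le\zeta b .$$
This is clear if $b\ge p$. If $b<p$, then $\zeta>h-p=\frac{a-1}2s$. Moreover $\xi>\frac12$ means $ab>p$, that is, $p-b<(a-1)b$. These two inequalities prove the claim.

Let $G(t):=0$ for $t\le\frac12$, and $G(t):=\log\frac{a-1}{a-2t}$ for $\frac12<t<\frac a2$. This function is convex and nondecreasing, and $G'(\xi)=1/\zeta$ on $\{\xi>\frac12\}$. Hence $\Psi:=G(\xi)$ satisfies $0\le\Psi\le\frac4\tau(\xi-\frac12)^+\le\frac4\tau b$. By \eqref{Dxi} and $a\ge\lambda$,
$$\eps^2\Delta\Psi\ge\mathbf 1_{\{\xi>1/2\}}\frac{s(b-p)}\zeta-C_\tau\eps^2b .$$
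On the other hand, \eqref{Ds} gives
$$ph=\frac{a^2}4(1-s)^2+\frac{a(a-1)}4s(1-s)=\frac{a^2}\lambda W+\frac{a(a-1)}{4\lambda}\big(2q^2+\eps^2\Delta(1-s)\big).$$
Put $\kappa:=a^2/\lambda$. Since $a\ge\lambda$, we have $a(a-1)/\lambda\le\kappa-1$. So \eqref{alg} implies
\begin{equation}\label{modica}
b^2-\kappa W-\frac{\kappa-1}2q^2\le\frac{a(a-1)}4\,\eps^2\Delta\Big(\Psi+\frac{1-s}\lambda\Big)+C_\tau\eps^2b .
\end{equation}
With $\delta':=2\frac{\kappa-1}{\kappa+1}$, the left-hand side of \eqref{modica} equals
$$\frac{\kappa+1}4\big(2(b^2-W)-\delta'\eps^2e\big).$$
As $\tau\to0$ we have $\kappa\to\max\{\lambda,1/\lambda\}$ and $\delta'\to\delta(\lambda)$, uniformly in $\lambda$. Choose $\tau$ so that $\delta'\le\delta(\lambda)+\sigma$. Now integrate \eqref{modica} against $\eps^{-2}\chi$, and use \eqref{Talg} together with $0\le\Psi+(1-s)/\lambda\le C_\tau w$.
\end{proof}

\section{Clearing-out without monotonicity}\label{s.clear}

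For $Z\subset\R^n$, let $\cH^m_\infty(Z)$ be the infimum of $\sum_i(\operatorname{diam}Z_i)^m$ over countable covers of $Z$. For a matrix $B$, let $\|B\|$ be its largest singular value and $\|B\|_1$ the sum of its singular values. Recall that $|\tr(B'B)|\le\|B'\|\,\|B\|_1$. The following statement is proved in the Appendix.

\begin{prop}\label{p.collapse}
Let $1\le m<n$ and $0<\sigma<1$. There is $\eta=\eta(n,\sigma)>0$ with the following property. For every compact $Z\subset B_1^n$ with $\cH^m_\infty(Z)<\eta$, there is a smooth map $F:B^n_1\to\R^n$ such that
$$|F(y)-y|\le\sigma\ \text{ and }\ \|\partial F\|\le1\ \text{ on }B^n_1,\qquad\|\partial F\|_1\le m-1+\sigma\ \text{ on }Z.$$
\end{prop}

\begin{thm}[clearing-out]\label{t.clear}
Suppose that $\delta(\lambda)\le\delta_0<1$. There are positive constants $\eps_0,r_0,\eta_0,C$, depending only on $M,\Lambda,\delta_0$, such that for $\eps\le\eps_0$, $0<r\le r_0$ and $x\in M$,
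$$\nu_\eps(B_r(x))\le\eta_0r^m\quad\Longrightarrow\quad w(x)\le C(\eps/r)^{1/3}.$$
\end{thm}

\begin{proof}
Let $\sigma\in(0,\frac18)$ be small. Until $\sigma$ is fixed, $C$ does not depend on it. Take $r_0:=\sigma$, and assume that $\eps/\sigma\le r\le r_0$ and $\nu_\eps(B_r)\le\eta_0r^m$, where all balls are centered at $x$. We claim that, if $\eta_0$ is small in terms of $\sigma$, then
\begin{equation}\label{decay}
\nu_\eps(B_{r/8})\le C\sigma\,\nu_\eps(B_r).
\end{equation}

Work in normal coordinates $y$ at $x$, and let $Z:=\bar B_{r/2}\cap\{w\ge\sigma\}$. By \eqref{nu3}, every ball of radius $\eps$ centered on $Z$ has $\nu_\eps$-measure at least $\sigma\eps^m/C$. A maximal $2\eps$-separated subset of $Z$ therefore has at most $C\sigma^{-1}\eps^{-m}\nu_\eps(B_r)$ points. Hence
$$\cH^m_\infty(r^{-1}Z)\le C\sigma^{-1}\eta_0 .$$
Choose $\eta_0$ so that this is less than $\eta(n,\sigma)$. After scaling, Proposition \ref{p.collapse} gives $F:B_r\to\R^n$ with $|F(y)-y|\le\sigma r$ and $\|\partial F\|\le1$, and with $\|\partial F\|_1\le m-1+\sigma$ on $Z$.

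Take $\chi\in C_c^\infty(B_{r/2};[0,1])$ with $\chi=1$ on $B_{r/4}$ and $r|d\chi|+r^2|\Delta\chi|\le C$. The vector field $X:=\chi\cdot(y-F(y))$ has covariant derivative
$$DX=\chi\,(I-\partial F)+O(\sigma).$$
View $T$ as an endomorphism. By \eqref{divT} and \eqref{nu1},
$$\int\chi\tr T\le\int\chi\tr(T\,\partial F)+C\sigma\nu_\eps(B_r).$$
By \eqref{Talg}, the Euclidean operator norm of $T$ is at most $(1+Cr^2)e$. On $Z$ we thus have $\tr(T\,\partial F)\le(m-1+C\sigma)e$. On $B_{r/2}\setminus Z$ we have $\tr(T\,\partial F)\le Ce\le C\sigma\eps^{-2}w$. Therefore
$$\int\chi\tr T\le(m-1)\int\chi e+C\sigma\nu_\eps(B_r).$$
Proposition \ref{p.trace}, applied with the fixed parameter $\frac12(1-\delta_0)$, gives the opposite bound
$$\int\chi\tr T\ge\Big(m-1+\frac{1-\delta_0}2\Big)\int\chi e-C\frac{\eps^2}{r^2}\nu_\eps(B_r).$$
Since $\eps/r\le\sigma$, it follows that $\int_{B_{r/4}}e\le C\sigma\nu_\eps(B_r)$. Using \eqref{nu2} with a cutoff between $B_{r/8}$ and $B_{r/4}$, we obtain \eqref{decay}.

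Now fix $\sigma$ so that $C\sigma\le\frac12\,8^{-m}$ in \eqref{decay}. Then the ratio $r^{-m}\nu_\eps(B_r)$ is at least halved when $r$ is replaced by $r/8$, and we can iterate. We reach a radius $r'\in[\eps/(8\sigma),\eps/\sigma)$ with
$$(r')^{-m}\nu_\eps(B_{r'})\le\eta_0(r'/r)^{1/3}.$$
As $r'\ge\eps$, the conclusion follows from \eqref{nu3}. In the remaining case $r<\eps/\sigma$, it follows from $w\le C$.
\end{proof}

\section{The energy-concentration set}\label{s.limit}

We now prove Theorem \ref{main}. Constants may depend on $\lambda$ from here on. Pass to a subsequence along which $\mu_\eps\to\mu$, $\nu_\eps\to\nu$ and $\frac1{2\pi}T_\eps\vol_g\to S\mu$ as measures, and set $\Sigma:=\spt\mu$. By Lemma \ref{l.nu}, \eqref{divT}, \eqref{Talg} and Proposition \ref{p.trace}, the measure $S\mu$ is divergence-free, and
\begin{equation}\label{limit}
C^{-1}\mu\le\nu\le C\mu,\qquad-g\le S\le g,\qquad\tr S\ge m-\delta(\lambda)>m-1 .
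\end{equation}

\subsection{Rectifiability and the limiting stress}

\begin{prop}\label{p.dens}
We have $\mu(B_r(x))\ge cr^m$ for $x\in\Sigma$ and $0<r<\operatorname{inj}(M)$. Moreover, $w_\eps\to0$ locally uniformly on $M\setminus\Sigma$.
\end{prop}

\begin{proof}
Suppose that $\nu(\bar B_{2r}(x))<\eta_0r^m$ for some $r\le r_0$. For small $\eps$, Theorem \ref{t.clear} applies at every point of $B_r(x)$. So $w_\eps\to0$ uniformly there, and $\mu(B_r(x))=0$ by \eqref{nu1}. Both assertions follow, since $\mu$ and $\nu$ are comparable.
\end{proof}

We use the following result of Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite[Proposition 3.1]{ADHR}. Let $\mathbf T$ be a matrix-valued measure on an open subset of $\R^n$, whose row-wise divergence is a measure and whose polar has rank at least $m$ almost everywhere. Then $|\mathbf T|\ll\cH^m$, and the restriction of $|\mathbf T|$ to the set where its upper $m$-density is positive is concentrated on an $m$-rectifiable set.

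\begin{prop}\label{p.rect}
The set $\Sigma$ is $m$-rectifiable, $\mu=\theta\cH^m\res\Sigma$, and assertions {\rm(ii)} and {\rm(iv)} of Theorem \ref{main} hold.
\end{prop}

\begin{proof}
In a chart, the divergence of $S\mu$ is a measure, produced by the Christoffel symbols. By \eqref{limit}, $S$ has rank at least $m$ and $|S\mu|$ is comparable to $\mu$. The quoted result and Proposition \ref{p.dens} show that $\mu$ is $m$-rectifiable. The density bound also gives $\cH^m\res\Sigma\le C\mu$, so $\Sigma$ is rectifiable and $\theta\ge c$ a.e.\ on $\Sigma$.

At $\mu$-a.e.\ $x$, the blow-ups of $S\mu$ converge to $\theta(x)S(x)\cH^m\res T_x\Sigma$, which must be divergence-free. Test this measure with $\varphi(y)\langle y,N\rangle v$, where $\varphi$ is a cutoff, $N\perp T_x\Sigma$ and $v$ is arbitrary. We find $S(x)N=0$. Hence $S\le\Pi$ by \eqref{limit}, and $\tr(\Pi-S)\le\delta(\lambda)$. Since $\Pi-S$ is nonnegative and vanishes on normal vectors, $\Pi-S\le\delta(\lambda)\Pi$. This proves (ii).

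If $m=1$, then $S=(\tr S)\Pi$ with $\tr S\ge1-\delta(\lambda)$, and (iv) is a restatement of (ii).
\end{proof}

\subsection{Convergence of level sets, and integrality in the self-dual limit}

The next proposition completes the proof of (i).

\begin{prop}
For $0<\rho<1$, the sets $\{|u_\eps|\le\rho\}$ converge to $\Sigma$.
\end{prop}

\begin{proof}
By Proposition \ref{p.dens}, these sets eventually lie in any given neighborhood of $\Sigma$. Conversely, suppose that $|u_\eps|>\rho$ on a fixed ball $B$ along a subsequence. We must show that $\mu(B)=0$.

Drop the index $\eps$, and let $\alpha:=|u|^{-2}\langle\nabla u,iu\rangle$ on $B$. Then $d\alpha=-\omega$ and $|\nabla u|^2=|d|u||^2+s|\alpha|^2$. For $0\le\chi\in C_c^\infty(B)$, testing the second equation in \eqref{EL} with $\chi\alpha$ gives
$$\int\chi(\eps^2|\omega|^2+s|\alpha|^2)=\eps^2\int\langle\omega,d\chi\wedge\alpha\rangle=O(\eps).$$
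The first equation gives $\Delta|u|=|u||\alpha|^2-\frac{\lambda_\eps}{2\eps^2}(1-s)|u|$. Testing this with $\chi(1-|u|)$, we get
\begin{align*}
&\int\chi\Big(|d|u||^2+\frac{\lambda_\eps}{2\eps^2}|u|(1-|u|)(1-s)\Big)\\
&\qquad=\int\chi|u|(1-|u|)|\alpha|^2+\int(1-|u|)\langle d\chi,d|u|\rangle=O(\eps).
\end{align*}
Since $|u|(1-|u|)\ge\frac\rho2(1-s)$, we conclude that $\int\chi e\to0$.
\end{proof}

For (v) we need two classical facts. The first is Taubes's theorem \cite{Tau,JT}: a finite-energy solution of \eqref{EL} on $\R^2$ with $\eps=\lambda=1$ has energy $2\pi|\ell|$, where $\ell$ is the degree of $u/|u|$ on large circles. The second is Allard's strong constancy lemma \cite[1.(4)]{All}. It concerns functions $f_j\ge0$, bounded in $L^1(B^m_2)$, which converge weakly as measures to a constant. If $df_j=\operatorname{div}R_j+h_j$ with $R_j,h_j\to0$ in $L^1$, then $f_j$ converges in $L^1(B_1^m)$.

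\begin{proof}[Proof of Theorem \ref{main}{\rm(v)}]
Since $\delta(1)=0$, part (ii) gives $S=\Pi$. So $\mu$ is the weight of a stationary rectifiable varifold. Fix a point $x$ where $S\mu$ and $\mu$ blow up to $\theta\Pi\,\cH^m\res P$ and $\theta\cH^m\res P$, with $\theta=\theta(x)>0$ and $P=T_x\Sigma$. This holds $\mu$-a.e. We show that $\theta$ is an integer, following the slicing scheme of \cite[Section 6]{PS}.

Take normal coordinates $(z,t)\in\R^2\times\R^m$ at $x$, with $P=\{z=0\}$. Dilate the solutions by factors tending to infinity slowly enough. We obtain solutions with parameters $\eps_j\to0$, for metrics converging smoothly to the Euclidean one, such that
$$\mu_j\to\theta\cH^m\res P,\qquad\tfrac1{2\pi}T_j\vol\to\theta\Pi\,\cH^m\res P,$$
and such that $\nu_j$ converges to a measure supported in $P$. The bounds $w_j\le C$ and $|dw_j|\le C/\eps_j$ are preserved. The tangential energy
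$$e_j^P:=\sum_{i=3}^n\big(|\nabla_{\partial_i}u_j|^2+\eps_j^2|\iota_{\partial_i}\omega_j|^2\big)=\frac12\sum_{i=3}^n\big(e_j\,g_j(\partial_i,\partial_i)-T_j(\partial_i,\partial_i)\big)$$
therefore tends to zero in $L^1_{\rm loc}$.

Fix $\chi\in C_c^\infty(B^2_{3/4};[0,1])$ with $\chi=1$ on $B^2_{1/2}$, and let $f_j(t):=\frac1{2\pi}\int\chi(z)e_j(z,t)\,dz$. For $i,k\ge3$ we have
$$T_j(\partial_i,\partial_k)=e_j\delta_{ik}+O(e_j^P)+o(1)e_j ,$$
and $e_j\to0$ in $L^1(\spt d\chi\times B_2^m)$. Testing \eqref{divT} with $\chi(z)\varphi(t)\partial_i$ shows that Allard's lemma applies. So $f_j\to\theta$ in $L^1(B_1^m)$. By Chebyshev's inequality and the weak $(1,1)$ maximal inequality, we can choose $t_j\in B^m_1$ such that
\begin{gather}
f_j(t_j)\to\theta,\qquad\sup_{0<r<1}r^{-m}\int_{B_1^2\times B_r^m(t_j)}e^P_j\to0,\label{good1}\\
\eps_j^{-2}\int_{B_1^2}w_j(\cdot,t_j)\le C_x,\qquad\eps_j^{-2}\int_{B_1^2\setminus B^2_{1/4}}w_j(\cdot,t_j)\to0.\label{good2}
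\end{gather}

Fix a small $\beta>0$. If $z\in B^2_{3/4}$ and $w_j(z,t_j)\ge\beta$, then the disk of radius $c\beta\eps_j$ around $z$ contributes at least $c\beta^3$ to $\eps_j^{-2}\int w_j(\cdot,t_j)$. By \eqref{good2}, such points eventually lie in $B^2_{1/3}$, and are covered by boundedly many disks of radius $\eps_j$. Pass to a subsequence and merge disks at distance $O(\eps_j)$. We obtain points $z_j^1,\dots,z_j^N\in B^2_{1/3}$, with mutual distances much larger than $\eps_j$, such that for all large $R$
$$w_j(\cdot,t_j)<\beta\quad\text{on }B^2_{3/4}\setminus\bigcup_kB^2_{R\eps_j}(z_j^k).$$
By \eqref{nu1} and \eqref{good2}, this region contributes at most $C_x\beta$ to $f_j(t_j)$.

Extract a bubble at each $(z_j^k,t_j)$. By \eqref{good1}, it satisfies $\nabla_{\partial_i}u=0$ and $\iota_{\partial_i}\omega=0$ on $\R^n$ for $i\ge3$. Its restriction to $\R^2\times\{0\}$ is therefore a finite-energy planar solution with $\eps=\lambda=1$, and has energy $2\pi|\ell_k|$. Letting $j\to\infty$ and then $R\to\infty$, we get
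$$\Big|\theta-\sum_k|\ell_k|\Big|\le C_x\beta .$$
As $\beta$ is arbitrary, $\theta$ is an integer.

Since $\theta>0$, some $\ell_k$ is nonzero when $\beta$ is small. The original sections then have zeros converging to $x$. This argument applies along any subsequence, and such points $x$ are dense in $\Sigma$. Together with Proposition \ref{p.dens}, this shows that $u_\eps^{-1}(0)\to\Sigma$.
\end{proof}

\subsection{The curvature forms}

For any pair $(u,\nabla)$, let
$$J:=\psi+(1-|u|^2)\omega=\omega+d\langle\nabla u,iu\rangle .$$
By \cite[Theorem 1.2(i)]{PPS}, if smooth pairs with $|u_\eps|\le1$ have bounded self-dual energies $E_{\eps,1}$, then $\frac1{2\pi}J_\eps$ converges subsequentially to an integral cycle $\Gamma$ Poincar\'e dual to $c_1(L)$. No equation is required.

\begin{proof}[Proof of Theorem \ref{main}{\rm(iii)}]
The quoted result applies because $E_{\eps,1}\le3E_{\eps,\lambda_\eps}$. We have
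$$\int|\langle\nabla_\eps u_\eps,iu_\eps\rangle|\le\eps\,\nu_\eps(M)\to0,$$
so $\omega_\eps$ and $J_\eps$ have the same limit. Finally, Young's inequality gives $\min\{1,\sqrt{\lambda_\eps}\}\,|J_\eps|\le e_\eps$.
\end{proof}

\begin{remark}\label{general}
Replace $W$ by $\frac12\int_s^1l(t)(1-t)\,dt$, where $l$ is a fixed smooth positive function. Let $l_-$ and $l_+$ be its minimum and maximum on $[0,1]$, and suppose that
$$\kappa_0:=\max\{1,l_+\}^2/l_-<3 .$$
Then (i)--(iv) hold with $2\frac{\kappa_0-1}{\kappa_0+1}$ in place of $\delta(\lambda)$, and with $l_-$ in place of $\lambda$ in (iii). Indeed, $\lambda$ becomes $l(s)$ in \eqref{EL}, \eqref{Ds} and \eqref{Dxi}, while \eqref{Dq} acquires a harmless term $O((1-s)q)$. In Proposition \ref{p.trace} one takes $a=\max\{1,l_+\}+\tau$ and $\kappa=a^2/l_-$, and uses
$$\tfrac{l_-}4(1-s)^2\le W,\qquad l_-s(1-s)\le2q^2+\eps^2\Delta(1-s).$$
The remaining arguments are unchanged.
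\end{remark}

\section{Examples from equivariant minimization}\label{s.ex}

In this section we fix $1<\lambda<3$ and prove Theorem \ref{example}.

\subsection{Planar energies}

Let $E$ denote $E_{1,\lambda}$ on $\R^2$, with polar coordinates $(r,\phi)$. For $\ell\in\mathbb Z$, let $\mathcal C_\ell$ be the affine space of smooth pairs $(v,B)$ equal to $(e^{i\ell\phi},\ell\,d\phi)$ outside a compact set. Set $\mathfrak m_\ell:=\inf_{\mathcal C_\ell}E$.

We use the following facts from Gustafson and Sigal \cite[Theorems 1 and 2]{GS}. For $\ell\ne0$ there is a smooth solution, the $\ell$-vortex, which minimizes $E$ among pairs $(f(r)e^{i\ell\phi},a(r)\,d\phi)$ with $f$ real, $1-f\in H^1(r\,dr)$, $a/r\in L^2_{\rm loc}(r\,dr)$ and $a'/r\in L^2(r\,dr)$. It approaches $(e^{i\ell\phi},\ell\,d\phi)$ exponentially fast. For $\lambda>1$ and $|\ell|\ge2$, its Hessian has a negative eigenvalue. Let $\mathfrak r_\ell$ be its energy, and put $\mathfrak r_0:=0$.

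\begin{lem}\label{l.gap}
The number $E_*:=\inf\{\mathfrak r_\ell+\mathfrak r_{\ell'}:\ell+\ell'=3\}$ satisfies $E_*>\mathfrak m_3$.
\end{lem}

\begin{proof}
Cutting off the tail of the vortex gives $\mathfrak m_\ell\le\mathfrak r_\ell$. If $|\ell|\ge2$, we can first lower the energy by a compactly supported perturbation, so the inequality is strict. Placing two configurations far apart and changing gauge gives $\mathfrak m_{\ell+\ell'}\le\mathfrak m_\ell+\mathfrak m_{\ell'}$. If $\ell+\ell'=3$, one of $|\ell|,|\ell'|$ is at least $2$, so $\mathfrak r_\ell+\mathfrak r_{\ell'}>\mathfrak m_3$. Finally, $|J|\le e$ gives $\mathfrak r_\ell\ge2\pi|\ell|$, so the infimum is attained.
\end{proof}

\subsection{Critical points with a screw symmetry}

Let $M=S^2\times S^2$. We use geodesic polar coordinates $(r,\phi)$ on the first factor and $(y,t)$ on the second, and write $R_\tau$ for the rotations about the poles. Let $L$ be the pullback of the bundle of degree $3$ on the first factor. We trivialize it over $\{r<\pi\}$ so that the section $e^{3i\phi}$ extends smoothly across $r=\pi$, and lift $R_\tau$ so that this section is invariant. For an integer $k\geq1$, the circle
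$$G_k:=\{(R_{k\tau},R_\tau):\tau\in\R\}$$
then acts on $L\to M$.

\begin{prop}\label{p.exist}
Let $\gamma>0$ be sufficiently small and $k:=\lfloor\gamma/\eps\rfloor$. For small $\eps$ there are smooth $G_k$-invariant critical points of $E_{\eps,\lambda}$, and their energies satisfy
$$\limsup_{\eps\to0}E_{\eps,\lambda}(u_\eps,\nabla_\eps)<4\pi E_* .$$
\end{prop}

\begin{proof}
Fix an invariant connection $\nabla_0$, and minimize among invariant pairs $(u,\nabla_0-iA)$ of class $W^{1,2}\subset L^4$. We may assume $|u|\le1$ by truncation, and $d^*A=0$ by an invariant change of gauge. Since $b_1(M)=0$, a minimizing sequence is then bounded in $W^{1,2}$, and a minimizer exists. Its first variation along any direction equals its first variation along the $G_k$-average of that direction, so it is a critical point. It is smooth by elliptic regularity in the Coulomb gauge, as in \cite[Appendix]{PS}.

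To bound its energy, let rotations act on $\mathcal C_3$ by
$$(v,B)^\tau:=(e^{3i\tau}v\circ R_{-\tau},\,R_{-\tau}^*B).$$
Choose a pair in $\mathcal C_3$ fixed by this action. By Lemma \ref{l.gap}, choose a second pair in $\mathcal C_3$ with energy $E'<E_*$. Given a small $\rho>0$, let $(v_y,B_y)$ be a smooth family of convex combinations of the two, equal to the first when $\sin y\le\rho$ and to the second when $\sin y\ge2\rho$.

On the slice $S^2\times\{(y,t)\}$, place the pair $(v_y,B_y)^{kt}$, shrunk by the factor $\eps$ and centered at $r=0$. Give the connection form no $dy$ or $dt$ component. The result is a smooth $G_k$-invariant pair on $L$. Its derivatives in $y$ and $t$ are supported in $\{r\le C\eps,\ \sin y\ge\rho\}$, and contribute at most $C_\rho\eps^2(1+k^2)$ to the energy. The total energy is therefore at most
$$4\pi E'+C\rho^2+C_\rho\gamma^2+o(1).$$
Choose first $\rho$ and then $\gamma$ small.
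\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Take the solutions of Proposition \ref{p.exist}. Suppose that a subsequential limit $\mu$ is the weight of a stationary $2$-varifold. Theorem \ref{main} applies, so $\Sigma=\spt\mu$ has finite area.

\emph{Step 1: the densities are constant.} Since $k\to\infty$, every element of the torus $\{(R_\tau,R_{\tau'})\}$ is a limit of elements of $G_k$. Thus $\mu$ is invariant under this torus. The two-dimensional orbits have area $4\pi^2\sin r\sin y$. Those contained in $\Sigma$ are locally finite in $\{\sin r\sin y>0\}$, hence isolated in $\Sigma$. By the constancy theorem \cite[Theorem 41.1]{Sim} they are minimal, which forces $r=y=\frac\pi2$.

Let $z_\pm$ be the poles of the first factor. Applying the constancy theorem again, we see that $\mu$ has constant density $\theta_\pm\ge0$ on $\{z_\pm\}\times\{0<y<\pi\}$. Over $\{0<y<\frac\pi2\}$, it has no mass outside these two surfaces. Put $\Theta:=2\pi(\theta_++\theta_-)$. Then $4\pi\Theta\le2\pi\mu(M)$, so Proposition \ref{p.exist} gives
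\begin{equation}\label{contra}
\Theta<E_* .
\end{equation}

\emph{Step 2: slices near $y=0$.} Fix $\sigma>0$, and recall that $\nu\le C\mu$. Average over the annuli $\{\frac1{2i}<y<\frac1i\}$ and use a diagonal argument. Along a subsequence $\eps_j$, we find points $p_j$ in the second factor with $y(p_j)\to0$ and
\begin{equation}\label{slice}
\int_{S^2\times\{p_j\}}(e_j+\sigma\eps_j^{-2}w_j)\le\Theta+C\sigma ,
\end{equation}
where $C$ does not depend on $\sigma$.

For $0\le\tau\le2\pi/k$, the rotation $R_\tau$ moves $p_j$ by at most $2\pi y(p_j)/k=o(\eps_j)$. Suppose that $w_j(z,p_j)\ge\beta>0$. By invariance and Lemma \ref{l.cpt}, for large $j$ we have $w_j(\cdot,p_j)\ge\beta/4$ on the $c\beta\eps_j$-neighborhood of the circle of latitude through $z$. Then \eqref{slice} gives $c\beta^2\sin r(z)\le C\eps_j/\sigma$. Thus there is $R=R(\beta,\sigma)$ such that, for large $j$,
\begin{equation}\label{confine}
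w_j(\cdot,p_j)<\beta\quad\text{outside }B_{R\eps_j}(z_+)\cup B_{R\eps_j}(z_-).
\end{equation}

\emph{Step 3: the bubbles are radial on the slice.} Extract bubbles at $(z_\pm,p_j)$ and restrict them to the plane tangent to the first factor. This gives smooth finite-energy pairs $(v_\pm,B_\pm)$ on $\R^2$, with $|v_\pm|\le1$ and $|v_\pm|\to1$ at infinity.

Let $Y:=\partial_\phi+k^{-1}\partial_t$. Invariance under $G_k$ gives a real function $\Phi_j$ on $M$ with
$$\nabla_Yu_j=i\Phi_ju_j,\qquad d\Phi_j=\iota_Y\omega_j .$$
Indeed, in a trivialization in which the lifted action has constant weight $c$, one takes $\Phi_j=c-A_j(Y)$. In the dilated coordinates, $Y$ converges to the rotation field of the plane, because $y(p_j)/(k\eps_j)\to0$. The functions $\Phi_j$ have locally bounded gradients, and are locally bounded where $|u_j|\ge\frac12$. So they converge subsequentially. In oriented polar coordinates, each limit pair $(v,B)$ therefore satisfies
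$$\nabla_{\partial_\phi}v=i\Phi v,\qquad d\Phi=\iota_{\partial_\phi}dB$$
for some real function $\Phi$.

The second identity shows that $dB$ is rotationally invariant. In the radial gauge, $B=a(r)\,d\phi$ with $a(r)=O(r^2)$ at the origin, and $\Phi+a$ is a constant $\ell$. The first identity becomes $\partial_\phi v=i\ell v$. Hence $\ell\in\mathbb Z$ and $v=f(r)e^{i\ell\phi}$. Replacing $f$ by $|f|$ does not increase the energy, so $E(v,B)\ge\mathfrak r_\ell$. Moreover,
$$J(v,B)=d\big[\big(\ell-(1-|f|^2)(\ell-a)\big)d\phi\big].$$
For large $r$, the function $(1-|f|^2)|\ell-a|$ is bounded by $Cr$ times the energy density, so it tends to zero along a sequence of radii. Thus $\int_{\R^2}J(v,B)=2\pi\ell$.

\emph{Step 4: conclusion.} Let $\ell_\pm$ be the two degrees. We have $\int_{S^2\times\{p_j\}}J_j=6\pi$. By \eqref{slice} and \eqref{confine}, the complement of the two disks contributes at most $C\beta/\sigma$ to this integral, since $|J_j|\le e_j\le\beta\eps_j^{-2}w_j$ there. Letting $j\to\infty$, $R\to\infty$ and $\beta\to0$ in turn, we get $\ell_++\ell_-=3$. By \eqref{slice},
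$$E_*\le\mathfrak r_{\ell_+}+\mathfrak r_{\ell_-}\le\Theta+C\sigma .$$
For small $\sigma$ this contradicts \eqref{contra}.
\end{proof}

\appendix
\section*{Appendix. Collapsing sets of small Hausdorff content}
\renewcommand{\thesection}{A}
\setcounter{thm}{0}
\setcounter{equation}{0}

We prove Proposition \ref{p.collapse}. The first step takes place in $\R^m$, and uses a theorem of Caffarelli, Nirenberg and Spruck \cite[Theorem 7.1]{CNS}. Let $\Omega\subset\R^m$ be a ball, $m\geq2$, and let $H(x,p)$ be smooth and positive on $\bar\Omega\times\R^m$. If the Dirichlet problem
$$\det\partial^2\varphi=H(x,\partial\varphi)\ \text{ in }\Omega,\qquad\varphi=0\ \text{ on }\partial\Omega$$
has a smooth strictly convex subsolution vanishing on $\partial\Omega$, then it has a strictly convex solution in $C^\infty(\bar\Omega)$.

\begin{lem}\label{l.MA}
Let $K\subset B_3^m$ be compact, with Lebesgue measure $|K|<\eta\le c(m)$. There is a smooth map $R:B_3^m\to\R^m$ such that $|R(y)-y|\le C(m)\eta^{1/m}$, the matrix $\partial R$ is symmetric with $0\le\partial R\le I$, and at each point of $K$ it has an eigenvalue at most $\frac12$.
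\end{lem}

\begin{proof}
Choose a smooth $f:\R^m\to(0,2]$ with $f\ge1$ on $K$ and $\int f<\eta$. If $m=1$, take $R(y):=y-\frac12\int_0^yf$. If $m\ge2$, solve
$$\det\partial^2\varphi=f(x+\partial\varphi)\ \text{ in }B_6,\qquad\varphi=0\ \text{ on }\partial B_6,$$
which is possible because $|x|^2-36$ is a subsolution. By convexity, the map $\Xi(x):=x+\partial\varphi(x)$ is injective and $\partial\Xi\ge I$. Hence
$$|\partial\varphi(B_6)|=\int_{B_6}f\circ\Xi\le\int_{B_6}(f\circ\Xi)\det\partial\Xi<\eta .$$
Let $h:=\max|\varphi|$. The set $\partial\varphi(B_6)$ contains the open ball $B_{h/12}$, so $h\le C\eta^{1/m}$, and we may assume $h<1$. By convexity, $|\partial\varphi|\le h$ on $B_5$. For $y\in B_3$, Brouwer's theorem applied to $x\mapsto y-\partial\varphi(x)$ on $\bar B_1(y)$ shows that $y\in\Xi(B_4)$.

Let $R:=\Xi^{-1}$ on $B_3$. Then $|R(y)-y|\le h$, and
$$\partial R(y)=\big(I+\partial^2\varphi(R(y))\big)^{-1}.$$
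For $y\in K$ we have $\det\partial^2\varphi(R(y))=f(y)\ge1$, so $\partial^2\varphi(R(y))$ has an eigenvalue at least $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.collapse}]
Let $N:=\binom nm$ and $\vartheta:=1-\frac1{2N^2}$. We first claim that, for every compact $Z'\subset B_2^n$ with $\cH^m_\infty(Z')<\eta\le c(m)$, there is a smooth $G:B^n_3\to\R^n$ with
\begin{equation}\label{step}
|G(y)-y|\le C\eta^{1/m},\qquad\|\partial G\|\le1,\qquad\|\Lambda^m\partial G\|\le\vartheta\ \text{ on }Z'.
\end{equation}
Here $\|\Lambda^mB\|$ is the product of the $m$ largest singular values of $B$.

Let $P_1,\dots,P_N$ be the coordinate $m$-planes. The projection of $Z'$ to $P_i$ has measure less than $\eta$. Apply Lemma \ref{l.MA} to this projection, and extend the resulting map by the identity in the orthogonal directions, obtaining $R_i:B_3^n\to\R^n$. Set $G:=\frac1N\sum_iR_i$. Then $\partial G$ is symmetric with $0\le\partial G\le I$, and the first two bounds in \eqref{step} hold.

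Fix $y\in Z'$. There are unit vectors $v_i\in P_i$ such that
$$I-\partial G(y)\ge\frac1{2N}\sum_iv_i\otimes v_i .$$
Let $V$ be spanned by eigenvectors for the $m$ largest eigenvalues of $\partial G(y)$, and let $\pi_V$ be the orthogonal projection onto $V$. By the Cauchy--Binet formula, $\sum_i\det(\pi_V|_{P_i})^2=1$. So $|\det(\pi_V|_{P_i})|\ge N^{-1/2}$ for some $i$. All singular values of $\pi_V|_{P_i}$ are at most $1$, hence each is at least $N^{-1/2}$, and $|\pi_Vv_i|^2\ge1/N$. The unit vector $v:=\pi_Vv_i/|\pi_Vv_i|\in V$ then satisfies $\langle\partial G(y)v,v\rangle\le\vartheta$. The $m$-th largest eigenvalue of $\partial G(y)$ is thus at most $\vartheta$, which proves \eqref{step}.

Now choose $k$ with $n\vartheta^{k/m}\le\sigma$, and then $\eta\le c(m)$ with $kC\eta^{1/m}\le\sigma$. Let $Z_0:=Z$. Inductively, let $G_j$ be the map associated with $Z_j$ by \eqref{step}, and set $Z_{j+1}:=G_j(Z_j)$. Each $G_j$ is $1$-Lipschitz, so $\cH^m_\infty(Z_j)<\eta$ for all $j$. The total displacement after $k$ steps is at most $\sigma$, so all images of $B_1^n$ stay in $B^n_2$.

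The composition $F:=G_{k-1}\circ\dots\circ G_0$ satisfies $|F(y)-y|\le\sigma$ and $\|\partial F\|\le1$. On $Z$ it satisfies $\|\Lambda^m\partial F\|\le\vartheta^k$, so its $m$-th largest singular value is at most $\vartheta^{k/m}$ there. Therefore
$$\|\partial F\|_1\le m-1+n\vartheta^{k/m}\le m-1+\sigma\quad\text{on }Z. \qedhere$$
\end{proof}

\end{document}
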